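\documentclass{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbf L}
\newcommand{\MM}{\mathbf M}
\newcommand{\one}{\mathbf 1}
\newcommand{\ii}{\mathrm i}
\newcommand{\rad}{\mathfrak r}
\newcommand{\Nt}{N_{\mathrm{tame}}}

\title{The Geodesic Two-Point Function\\ of Liouville Quantum Gravity\\ at Large Distance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The geodesic two-point function of two-dimensional quantum gravity is the partition function, at cosmological constant $\lambda$, of spheres with two marked points at distance $r$. Ambj{\o}rn and Watabiki computed it for pure gravity. They predicted that it also decays exponentially in the presence of matter, with a mass proportional to $\lambda^{1/d}$, where $d$ is the Hausdorff dimension. We prove this for Liouville quantum gravity with any parameter $\gamma\in(0,2)$, in the sharp Ornstein--Zernike form: the two-point function is a \emph{pure exponential}, up to an exponentially small relative error. The same holds for any pair of equal vertex insertions obeying the Seiberg bound, with a mass which increases strictly with their scaling dimension. We deduce the exact tail of the distance profile of the unit area sphere. It follows Fisher's law, with exponent $d/(d-1)$ and a power-law prefactor fixed by the string susceptibility exponent. The proof rests on a decomposition of the sphere at confluence points of geodesics, and on a mass gap for the irreducible pieces.
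\end{abstract}

\section{Introduction}

In 1995, Ambj{\o}rn and Watabiki \cite{AW} proposed to read the critical properties of two-dimensional quantum gravity from one observable, the \emph{geodesic two-point function} $G_\lambda(r)$. This is the total weight of spherical surfaces carrying two marked points at distance $r$, a surface of area $A$ being counted with a factor $e^{-\lambda A}$. For pure gravity, the transfer matrix of \cite{KKMW} led them, in suitable units, to
\begin{equation}
G_\lambda(r)=\lambda^{3/4}\,\frac{\cosh(\lambda^{1/4}r)}{\sinh^3(\lambda^{1/4}r)}\ .
\label{eq:pure}
\end{equation}
This formula was later recovered from planar maps \cite{BDG} and from the Brownian snake \cite{Delmas}.

No such formula is known when gravity is coupled to conformal matter. The prediction of \cite[Eqs.~(10), (15), (23)]{AW} is that, for large $r$,
\begin{equation}
G_\lambda(r)\approx e^{-m\lambda^{1/d}r}\ ,\qquad\text{and, at unit area,}\qquad
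\Pr(\text{distance}>r)\approx e^{-c\,r^{d/(d-1)}}\ ,
\label{eq:pred}
\end{equation}
where $d$ is the Hausdorff dimension; see also \cite{AJW} and \cite[Sec.~1.1.3]{Rolf}. The second estimate is the analogue of Fisher's law for polymers. For pure gravity, the existence of a decay rate follows from gluing two triangulations along marked edges, but the extension of this argument to matter was left open in \cite{AW}. Such a subadditivity argument says nothing, in any case, about corrections to the exponential. The form of the tail was also questioned in \cite[Sec.~3]{AAMT}, on the heuristic ground that a long thin tube should not feel the matter at all.

These questions have a precise meaning in Liouville quantum gravity (LQG). Its parameter $\gamma\in(0,2)$ covers all central charges $c<1$. Its metric was constructed in \cite{DDDF,GM}, and has a dimension $d=d_\gamma>2$ which increases strictly with $\gamma$ \cite{DingG,GP}. For $\gamma=\sqrt{8/3}$ the quantum sphere is the Brownian sphere \cite{MS}, and \eqref{eq:pure} applies. For other $\gamma$, the closest published estimates that we know of are the superpolynomial concentration of crossing distances \cite{DFGPS} and the finiteness of all moments of the area of a metric ball \cite{AFS}. They do not reach the exponential scale of \eqref{eq:pred}.

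Here we prove \eqref{eq:pred} for every $\gamma\in(0,2)$, with true equivalents. With $\gamma_{\mathrm S}=1-4/\gamma^2$ the string susceptibility exponent, we show that
\[
G_\lambda(r)=C\,\lambda^{\frac1d-\gamma_{\mathrm S}}\,e^{-m\lambda^{1/d}r}\left(1+O\big(e^{-\epsilon\lambda^{1/d}r}\big)\right)
\]
for some positive constants $C,m,\epsilon$. The distance $R$ between two typical points of the unit area sphere then satisfies
\[
\Pr(R>x)\underset{x\to\infty}{\sim}\frac Cm\sqrt{\frac d{2\pi(d-1)}}\ y^{\frac12-\gamma_{\mathrm S}}\,e^{-(d-1)y}\ ,\qquad y=\Big(\frac{mx}d\Big)^{\frac d{d-1}}\ .
\]
In particular, the tail of the continuum profile does depend on the matter. By the convergence announced in \cite{OAI}, which we do not use, this is also the tail of the limiting distance profile of spanning-tree and critical Fortuin--Kasteleyn maps with $0<q<4$. We do not compute $m$, which depends on the normalization of the metric.

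Our strategy is that of Ornstein--Zernike theory \cite{CC,CIV}: cut a long object into irreducible pieces, and show that the pieces have a strictly larger mass than the whole. Confluence points were used before to localize LQG geodesics, in \cite{GPS,BBG}. Here they must be produced under an exponential tilt by the distance, which is far from the typical behavior of the field.

\medskip
Section~\ref{sec:def} describes the quantum sphere as a Markov process along a cylinder and gives the full statement, Eqs.~\eqref{eq:main} and \eqref{eq:tail}.

Section~\ref{sec:stab} compares distances with areas. A Gaussian decoupling inequality yields a stretched exponential bound, Eq.~\eqref{eq:Wtail}, for the length of a loop at fixed area. Its exponent exceeds $d/(d-1)$, which leads to a criterion, Eq.~\eqref{eq:crit}, for the finiteness of exponential moments.

Section~\ref{sec:dec} cuts the sphere into irreducible pieces. It ends with an exact relation, Eq.~\eqref{eq:renewal}, between the Laplace transform of $G_\lambda$ and a compact transfer operator. Section~\ref{sec:gap} establishes the mass gap, Eq.~\eqref{eq:gap}.

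Section~\ref{sec:asym} carries out the singularity analysis, first at fixed cosmological constant and then at fixed area. It closes with the dependence of the mass on the insertions and with the example of pure gravity.

\section{The quantum sphere and its two-point function}
\label{sec:def}
\subsection{Liouville measure and metric}

We fix $\gamma\in(0,2)$ and set
\[
Q=\frac2\gamma+\frac\gamma2\ ,\qquad d=d_\gamma>2\ ,\qquad \xi=\frac\gamma d\ ,\qquad \delta=\frac d{d-1}\ .
\]
Let $h$ be a whole-plane Gaussian free field (GFF) with zero average on the unit circle, and let $\mu_h$ and $D_h$ be its LQG measure \cite{DS} and metric \cite{GM}. We use freely their standard properties, for which see \cite[Sec.~2]{GPS}. The metric is a length metric inducing the Euclidean topology. Its closed bounded sets are compact, so that geodesics exist. On an open set $V$, the measure and the internal metric $D^V_h$ depend only on $h|_V$. Almost surely, for all continuous $f$, adding $f$ to $h$ multiplies the area element by $e^{\gamma f}$ and the length element by $e^{\xi f}$. Pulling back by a conformal map $\psi$ amounts to replacing $h$ by $h\circ\psi+Q\log|\psi'|$.

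We also need the following two results.
\begin{itemize}
\item[(A)] \emph{Moments} \cite[Prop.~3.1]{DFGPS}. Let $K_1,K_2$ be disjoint connected compact subsets, not reduced to points, of a connected open set $V$. Then $D_h^V(K_1,K_2)$ has finite moments of all orders. By concatenating finitely many crossings, the same is true of the length of the shortest loop around a given annulus.
\item[(B)] \emph{Confluence} \cite[Thm.~1.2]{GPS}. Almost surely, for each neighborhood $U$ of $0$, there are a neighborhood $U'\subset U$ of $0$ and a point $z\in U\setminus U'$ such that every $D_h$-geodesic from $U'$ to $\mathbb C\setminus U$ passes through $z$.
\end{itemize}

\subsection{The sphere as a Markov process}
\label{sec:markov}

We work on the cylinder $\R\times(\R/2\pi\mathbb Z)$, with coordinates $(t,\theta)$. We write $S_t$ for the circle at abscissa $t$, and use an interval of $\R$ to denote the corresponding strip. Consider the field
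\[
\phi(t,\theta)=X_t+\sum_{n\ge1}n^{-1/2}\,Y_n(t)\cdot(\cos n\theta,\sin n\theta)\ .
\]
Under $\PP_x$, the process $X$ is a two-sided Brownian motion with $X_0=x$, the $Y_n$ are stationary $\R^2$-valued Ornstein--Uhlenbeck processes with covariance $e^{-n|t-t'|}\,\mathrm{Id}$, and all are independent. Under $\PP_0$, the field $\phi$ has the law of $h\circ\exp$.

The \emph{state} $(X_t,(Y_n(t))_n)$ is a continuous Markov process in the Hilbert space with squared norm $X^2+\sum n^{-2}|Y_n|^2$. It is stationary and reversible under the infinite measure $\PP=\int dx\,\PP_x$. Let $\mathfrak p(\eta,\eta')$ be its transition density at time $2$ with respect to its stationary measure. This is a Gaussian kernel times a product of Mehler kernels with parameters $e^{-2n}$. It is therefore \emph{positive, and bounded on bounded sets}.

Fix an insertion $\alpha<Q$ and set
\[
a=Q-\alpha>0\ ,\qquad b=2a/\gamma\ .
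\]
The Liouville field $\LL$ is the law of $\phi-a|t|$ under $\int dx\,e^{-2ax}\,\PP_x$. By Girsanov's formula,
\begin{equation}
\LL=e^{-aX_t-aX_{t'}-a^2(t'-t)/2}\;\PP\qquad\text{on the field in }[t,t']\ ,
\label{eq:girs}
\end{equation}
first for $t\le0\le t'$. Hence $\LL$ is translation invariant and \eqref{eq:girs} holds for all $t<t'$. Given the field in $[t,t']$, the two outer parts are independent copies of the Markov process, run outwards with drift $-a$. Given the field outside a bounded strip, the field inside is a \emph{bridge}: a zero-boundary GFF plus a harmonic function determined by the two boundary states.

Let $t_*$ be the time at which $X$ is maximal. For $L>0$, we define
\[
\MM=\LL[\ \cdot\ ;\,0\le t_*<L]\ .
\]
Modulo translations and up to a constant factor, $\MM$ does not depend on $L$. It is the two-pointed quantum sphere of \cite{DMS} with insertions $\alpha$; see \cite[App.~B]{AHS}. The value of $L\ge8$ will be chosen in Section~\ref{sec:gates}. We call $(jL,jL+L)$ the \emph{cell} $j$. If $F_j$ denotes the translate by $jL$ of a functional $F_0\ge0$, translation invariance gives
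\begin{equation}
\MM\Big[\sum_{j\in\mathbb Z}F_j\Big]=\LL[F_0]\ .
\label{eq:transport}
\end{equation}

\subsection{The two-point function}

For $-\infty\le t<t'\le\infty$, let $\chi(t,t')$ be the infimum of the lengths of paths from $S_t$ to $S_{t'}$, where $S_{\pm\infty}$ are the two ends of the cylinder. Let $\zeta(t,t')$ be the infimum of the lengths of non-contractible loops in $(t,t')$. Both depend only on the field in the open strip $(t,t')$; for $\chi$ this uses the continuity of the metric. A crossing of a strip meets every non-contractible loop in it. Thus, for $t_0\le t_1<t_2\le t_3$,
\begin{equation}
\chi(t_0,t_3)\le\chi(t_0,t_2)+\zeta(t_1,t_2)+\chi(t_1,t_3)\ .
\label{eq:glue}
\end{equation}
In the other direction, $\chi(t,t')$ is at least the sum of the crossing distances of any disjoint substrips.

Let $A$ be the total area, let $D=\chi(-\infty,\infty)$ be the distance between the marked points, and let $R=D/A^{1/d}$. Under $\MM$, the variable $X_0$ has density $e^{-2ax}$ and is independent of $\phi-X_0$, which determines $R$. The law of $(A,R)$ is therefore of the form $A^{-b-1}dA\otimes\nu(dR)$. The \emph{geodesic two-point function} is the density of $D$ under $e^{-\lambda A}\MM$, namely
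\begin{equation}
G_\lambda(r)=\frac dr\int\nu(dR)\,\Big(\frac Rr\Big)^{bd}e^{-\lambda(r/R)^d}
=\lambda^{b+\frac1d}\,G_1(\lambda^{1/d}r)\ .
\label{eq:G}
\end{equation}

For $\alpha=\gamma$ we have $b=-\gamma_{\mathrm S}$, and the marked points are typical for the area measure \cite{DMS}. The measure $\nu$ is then finite, and once $\MM$ is normalized it is the distance profile of the unit area sphere. This is the case discussed in the Introduction. In general, $\alpha=\gamma(1-\Delta)$ is the gravitational dressing of an operator of quantum dimension $\Delta$.

\begin{thm}\label{thm}
Let $\gamma\in(0,2)$ and $\alpha<Q$. There are constants $m,C,\epsilon\in(0,\infty)$ such that, uniformly for $\lambda>0$ and $\lambda^{1/d}r\ge1$,
\begin{equation}
G_\lambda(r)=C\,\lambda^{b+\frac1d}\,e^{-m\lambda^{1/d}r}\left(1+O\big(e^{-\epsilon\lambda^{1/d}r}\big)\right).
\label{eq:main}
\end{equation}
With $y=(mx/d)^\delta$, we have
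\begin{equation}
\nu(R>x)\underset{x\to\infty}{\sim}\frac Cm\sqrt{\frac\delta{2\pi}}\ y^{b+\frac12}\,e^{-(d-1)y}\ .
\label{eq:tail}
\end{equation}
At fixed $\gamma$, the mass $m$ is a strictly decreasing function of $\alpha$.
\end{thm}

The rest of the paper is the proof. We study the transform
\begin{equation}
\Psi(s,\lambda)=\MM\big[e^{sD-\lambda A};D>1\big]=\int_1^\infty dr\,e^{sr}G_\lambda(r)\ ,
\label{eq:Psi}
\end{equation}
and \emph{define} $m$ as the abscissa of convergence of $\Psi(\cdot,1)$. Below, $c$ and $c'$ denote positive constants which may change from line to line.

\section{Distances versus areas}
\label{sec:stab}
\subsection{A decoupling inequality}

Let $V$ be a disc or a round annulus. Let $V_1,\dots,V_k$ be images of $V$ under translations and dilations, each point belonging to at most $M$ of them. Let $F_i\ge0$ depend only on $h|_{V_i}$ \emph{modulo an additive constant}. We claim that
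\begin{equation}
\E\prod_{i=1}^kF_i\le\prod_{i=1}^k\big(\E F_i^{\,p}\big)^{1/p}\ ,
\label{eq:dec}
\end{equation}
where $p\ge1$ depends on $V$ and $M$, but not on $k$. This is a massless relative of the checkerboard estimates of \cite{GRS}.

We use the following form of the Brascamp--Lieb inequality \cite[Thm.~1]{CDP}. Suppose that the covariance matrix of a family of centered, jointly Gaussian vectors is at most $p$ times its block-diagonal part. Then \eqref{eq:dec} holds for non-negative functions of these vectors.

Let $f$ be smooth with compact support. By the Poincar\'e inequality and the Sobolev extension theorem, there are compactly supported $f_i\in H^1(\mathbb C)$ such that $f_i-f$ is constant on $V_i$ and $\int|\nabla f_i|^2\le c_V\int_{V_i}|\nabla f|^2$. The constant $c_V$ is scale invariant. With $p=Mc_V$, the Dirichlet norms thus obey $\sum\|f_i\|_\nabla^2\le p\|f\|_\nabla^2$.

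Now let $g_i$ be test functions of zero integral supported in $V_i$, and let $\sigma_i^2=\operatorname{Var}(h,g_i)$. Since $\sigma_i$ is the dual Dirichlet norm of $g_i$,
\[
\int f\sum_ig_i=\sum_i\int f_ig_i\le\sum_i\|f_i\|_\nabla\,\sigma_i\le\|f\|_\nabla\Big(p\sum_i\sigma_i^2\Big)^{1/2}.
\]
Hence $\operatorname{Var}\sum_i(h,g_i)\le p\sum_i\sigma_i^2$, which is the required condition. This proves \eqref{eq:dec} when each $F_i$ involves finitely many test functions. The general case follows by martingale approximation and Fatou's lemma.

\subsection{Length of a loop at fixed area}
\label{sec:loop}

Call \emph{$(z,r)$-loop} a closed path in $\{r<|\cdot-z|<2r\}$ with non-zero winding number around $z$, and set
\[
W(z,r)=\frac{\inf\{D_h\text{-length of a }(z,r)\text{-loop}\}}{\mu_h(B(z,2r))^{1/d}}\ .
\]
This ratio is finite and depends only on $h|_{B(z,2r)}$ modulo constants. Its tail $q(x)=\Pr(W(z,r)>x)$ does not depend on $(z,r)$. Let us show that
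\begin{equation}
q(x)=O\big(e^{-x^\beta}\big)\qquad\text{for every }\beta<\frac d{d-2}\ .
\label{eq:Wtail}
\end{equation}

First, a $(z,r)$-loop and a $(z',r)$-loop meet whenever $r<|z-z'|<2r$. Indeed, each has a point outside the disc of radius $2r$ containing the other. If they were disjoint, each would therefore lie in the unbounded complementary component of the other. But both wind around $(z+z')/2$. The first point of their union on a ray from there lies on one loop and is surrounded by the other, a contradiction.

Cut $\{1<|z|<2\}$ into $2n$ concentric rings of equal width, and let $r=1/(8n)$. On the median circle of each ring, place equally spaced points $z_k$, with consecutive distances in $(r,2r)$. There are at most $32\pi n$ of them. The discs $B(z_k,2r)$ lie in the ring and have bounded overlap. Following successive $(z_k,r)$-loops from one intersection to the next produces a $(0,1)$-loop.

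At least $n$ rings have area at most $\mu_h(B(0,2))/n$. For each of those, H\"older's inequality gives
\[
W(0,1)\le\max_kW(z_k,r)\sum_k\left(\frac{\mu_h(B(z_k,2r))}{\mu_h(B(0,2))}\right)^{1/d}\le c_0\,n^{1-\frac2d}\max_kW(z_k,r)\ .
\]
So, if $W(0,1)>c_0n^{1-2/d}x$, there are $n$ discs in distinct rings which all have $W>x$. These discs are disjoint, and can be chosen in at most $2^{2n}(32\pi n)^n$ ways. By \eqref{eq:dec},
\begin{equation}
q\big(c_0\,n^{1-\frac2d}\,x\big)\le\big(128\pi n\,q(x)^{1/p}\big)^n\ .
\label{eq:boot}
\end{equation}

We use this inequality twice. For a fixed $n\ge2p$ it gives $q(Kx)\le c'q(x)^2$ for some $K>1$. Since $q(x)\to0$, iteration yields $q(x)=O(e^{-x^c})$ for some $c>0$. We then take $x=(\log n)^{2/c}$, for which the right-hand side of \eqref{eq:boot} is at most $e^{-n}$ at large $n$. This proves \eqref{eq:Wtail}.

Since $\delta<d/(d-2)$, the variable $W^\delta$ has \emph{exponential moments of all orders}.

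\subsection{Exponential moments on the cylinder}

We attach to cell $j$ the length
\[
\Delta_j=\zeta(jL,jL+1)+\zeta(jL+L-1,jL+L)+\chi(jL,jL+L+1)\ ,
\]
and the total area $A_j$ of the three cells $j-1,j,j+1$. Concatenating loops and crossings as in \eqref{eq:glue} shows that $D\le\sum_j\Delta_j$. By (A), $\Delta_0$ has all its moments under $\PP_0$. By the drift and the Borel--Cantelli lemma, $\Delta_j$ decays exponentially in $|j|$, $\LL$-almost everywhere.

After mapping to the plane, the two loops and the crossing in $\Delta_0$ can be built, as above, from a fixed finite family of $(z,r)$-loops whose discs lie in the three cells. The term $Qt$ from the change of coordinates is bounded there. So $W_0=\Delta_0/A_0^{1/d}$ is at most a constant times a finite sum of variables $W(z,r)$, and
\begin{equation}
\E_0\,e^{cW_0^\delta}<\infty\qquad\text{for all }c>0\ .
\label{eq:W0}
\end{equation}

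Call a functional \emph{local} if it depends only on the field in the cells $-1,0,1$, modulo constants. Triples of consecutive cells are homothetic annuli in the plane, with overlap $3$. Hence \eqref{eq:dec} applies to the translates of a local functional. From now on, $p$ denotes the corresponding exponent.

Fix $s,\lambda>0$ and an event $E_0$ depending on the field in the cells $-1,0,1$, additive constant included. Let $E_j$ be its translates. Define the local functional
\begin{equation}
Z_0(\phi)=\sup_{x\in\R}\Big(s\Delta_0\one_{E_0}-\frac\lambda3A_0\Big)(\phi+x)\ ,
\qquad 0\le Z_0\le c\,s^\delta\lambda^{-\frac1{d-1}}W_0^\delta\ .
\label{eq:Z}
\end{equation}
The upper bound comes from maximizing $sW_0y^{1/d}-\lambda y/3$ over $y>0$. We shall use only two explicit choices of $E_0$, for which $Z_0$ is clearly measurable. Our criterion is
\begin{equation}
\E_0\,e^{2pZ_0}<e^{pa^2L}\quad\Longrightarrow\quad
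\MM\Big[\exp\Big(s\sum_j\Delta_j\one_{E_j}-\lambda A\Big);D>1\Big]<\infty\ .
\label{eq:crit}
\end{equation}

To prove it, call a pair $i\le j$ \emph{heavy} if $\min(\Delta_i,\Delta_j)\ge\frac13(1+j-i)^{-2}$. There are finitely many heavy pairs. If there are none, pairing every index with one that maximizes $\Delta$ gives $\sum_k\Delta_k\le\frac13(\frac{\pi^2}3-1)<1$. So on $\{D>1\}$ there is a heavy pair $(i,j)$ with maximal $j-i$.

For $k>j$, the pair $(i,k)$ is not heavy, which forces $\Delta_k<\frac13(1+k-i)^{-2}$. The same argument applies on the left, so the indices outside $[i,j]$ contribute less than $1$ to $\sum_k\Delta_k$. Using $A\ge\frac13\sum_{k=i}^jA_k$ and \eqref{eq:transport}, we bound the integral in \eqref{eq:crit} by
\begin{equation}
e^s\sum_{n\ge0}\LL\big[e^{Z_0+\dots+Z_n};\,(0,n)\text{ heavy}\big]\ .
\label{eq:heavy}
\end{equation}

We evaluate each term by \eqref{eq:girs} on $[t,t']=[-L,(n+2)L]$. The indicator that $(0,n)$ is heavy is at most $c\,(1+n)^{c'}\Delta_n^{a/\xi}\min(1,\Delta_0^{2a/\xi})$. The factor $e^{-aX_{t'}}\Delta_n^{a/\xi}$ does not depend on the additive constant, and under $\PP_x$,
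\[
e^{-aX_t}\min\big(1,\Delta_0^{2a/\xi}\big)\le e^{-a|x|}\;e^{a(X_0-X_t)}\Big(1+\big(e^{-\xi X_0}\Delta_0\big)^{2a/\xi}\Big).
\]
Apart from $e^{-a|x|}$, all these factors have moments of every order, uniformly in $x$ and $n$. We apply the Cauchy--Schwarz inequality, then \eqref{eq:dec}, and integrate over $x$. The $n$-th term of \eqref{eq:heavy} is at most
\[
c\,(1+n)^{c'}\,e^{-a^2nL/2}\,\big(\E_0\,e^{2pZ_0}\big)^{\frac{n+1}{2p}}\ ,
\]
and \eqref{eq:crit} follows.

Take first for $E_0$ the sure event. By \eqref{eq:W0} and \eqref{eq:Z}, the criterion holds for small $s$. Thus
\begin{equation}
\text{for every }\lambda>0\text{ there is }s>0\text{ with }\Psi(s,\lambda)<\infty\ .
\label{eq:small}
\end{equation}
In particular $m>0$. Since $G_\lambda$ is decreasing, \eqref{eq:G} also shows that $G_\lambda(r)$ is finite for all $r,\lambda>0$, and that $\Psi(\cdot,\lambda)$ has abscissa of convergence $m\lambda^{1/d}$.

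\section{Decomposition into irreducible pieces}
\label{sec:dec}
\subsection{Funnels}

Fix $0<t_1<t_2<\ell$. The strip $V=(0,\ell)$ is a \emph{funnel} if its area is at least $1$, its crossing distance exceeds $1$, and there is a point $z$ of the strip $[t_1,t_2]$ such that
\begin{equation}
D^V(w,w')=D^V(w,z)+D^V(z,w')\qquad\text{for all }w\in S_{t_1},\ w'\in S_{t_2}\ .
\label{eq:funnel}
\end{equation}
The possible points $z$ form a compact set, from which we choose one measurably and call it the \emph{neck}. These notions depend only on the field in $V$, and extend to the translates of $V$.

Let us check that, for suitable $t_1,t_2,\ell$, funnels have positive $\PP$-measure. Apply (B) to the unit disc. For large $k$, with probability at least $3/4$, all geodesics between the circles of radii $e^{-k}$ and $1$ pass through one point lying between these circles.

Apply (B) again, to $U=B(0,e^{-k})$. None of these geodesics enters the corresponding $U'$, since it would otherwise visit the new confluence point twice. Their lengths are bounded, so they also stay in a bounded set. Hence, for large $k'$ and with probability at least $1/2$, they moreover all lie in $\{e^{-k'}<|z|<e^{k'}\}$. Then \eqref{eq:funnel} holds in the strip $(-k',k')$ for the field $\phi+Qt$.

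On this strip, $\phi+Qt$ and $\phi$ have equivalent laws under $\PP$. Adding a large constant preserves \eqref{eq:funnel} and ensures the other two conditions. This proves our assertion, and we fix $t_1,t_2,\ell$ accordingly.

\medskip
Distances add up at necks. Let $V_1,\dots,V_k$ be disjoint funnels, ordered from left to right, with necks $z_1,\dots,z_k$. Set $z_0=-\infty$ and $z_{k+1}=+\infty$. Let $B_i$ be the smallest open strip containing $V_i$ and $V_{i+1}$, with $B_0$ and $B_k$ extending to $-\infty$ and $+\infty$ respectively. Then
\begin{equation}
D=\sum_{i=0}^kD^{B_i}(z_i,z_{i+1})\ .
\label{eq:add}
\end{equation}

The inequality $\le$ is clear. For the converse, take a path $P$ from $-\infty$ to $+\infty$, and let $S_i^\pm$ be the two circles of $V_i$ that appear in \eqref{eq:funnel}. Let $\tau_i$ be the first visit of $P$ to $S_i^+$, with $\tau_{k+1}=\infty$, and let $\sigma_i$ be its last visit to $S_i^-$ before $\tau_i$. Let $\sigma_i'$ be its last visit to $S_i^-$ before $\tau_{i+1}$, and let $\tau_i'$ be its next visit to $S_i^+$.

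The time intervals $[\sigma_i,\tau_i]$ and $[\sigma_i',\tau_i']$ are crossings from $S_i^-$ to $S_i^+$ inside $V_i$, and they are equal or disjoint. In both cases, \eqref{eq:funnel} shows that the length of $P$ on $[\sigma_i,\tau_i']$ is at least
\[
D^{V_i}(P(\sigma_i),z_i)+D^{V_i}(z_i,P(\tau_i'))\ .
\]
Furthermore $\tau_i'<\sigma_{i+1}$, and $P$ stays in $B_i$ between these two times. It also stays in $B_0$ before $\sigma_1$, and in $B_k$ after $\tau'_k$. Summing the lengths proves \eqref{eq:add}.

\subsection{Gates and pieces}
\label{sec:gates}

We now take $L=2\ell+8$. In cell $0$, and by translation in every cell, we mark three consecutive strips,
\[
V_0^-=(3,3+\ell)\ ,\qquad O_0=(3+\ell,5+\ell)\ ,\qquad V_0^+=(5+\ell,L-3)\ .
\]
We call $O_0$ the \emph{core}. When $V_j^-$ and $V_j^+$ are funnels, let $\Lambda_j$ be the distance between their necks, internal to $(jL+3,jL+L-3)$.

A state is \emph{regular} if its norm is at most $K_0$ and if the half-cylinder grown from it with drift $-a$ has area at most $K_0$ with probability at least $1/2$. Almost every state is regular for $K_0$ large enough. We can therefore fix an integer $K_0$ so that the following two events have positive $\PP$-measure: $V_0^-$ is a funnel and its right boundary state is regular; $V_0^+$ is a funnel and its left boundary state is regular. By the Markov property and the positivity of $\mathfrak p$, so has their intersection.

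Finally, we give each cell an independent mark $u_j$, uniform in $[0,1]$. Cell $j$ is a \emph{gate} if
\begin{equation}
V_j^\pm\text{ are funnels,}\quad\text{both boundary states of }O_j\text{ are regular,}\quad u_j\le e^{-\Lambda_j^2}\ .
\label{eq:gate}
\end{equation}
This event has positive measure. The marks serve to make the kernel \eqref{eq:J} below both bounded and positive. The number $N$ of gates satisfies $D>2N$.

Removing the cores of all the gates cuts a sphere with $N=k\ge1$ into a left piece $\omega_0$, middle pieces $\omega_1,\dots,\omega_{k-1}$ and a right piece $\omega_k$. At each finite end, a piece has a regular boundary state and a funnel. None of the complete cells that it contains is a gate. These conditions involve the piece alone, marks included, and they characterize the possible pieces.

Let $A(\omega)$ be the area of a piece. Let $D(\omega)$ be the internal distance between the necks of its two end funnels, or between its neck and its end at infinity. By \eqref{eq:add}, $D$ is the sum of the $D(\omega_i)$ and of the lengths $\Lambda_j$ of the gates. Similarly, $A$ is the sum of the $A(\omega_i)$ and of the areas of the cores.

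We define measures $\rho_-,\rho,\rho_+$ on left, middle and right pieces, modulo translations by $L\mathbb Z$. Take the marginal of $\LL$ on the relevant strip, multiply it by $e^{aX_t}$ for each finite end $t$, and restrict it to the conditions above. For $\rho$, sum over the possible widths $nL-2$, $n\ge1$. The measure $\rho$ is non-zero by the argument used for gates. So are $\rho_\pm$, since a sphere with a gate has a first one and a last one.

By \eqref{eq:girs} and the Markov property, the joint law of the pieces is the product of these measures, times a factor $e^{-a^2}\mathfrak p(\eta,\eta')$ for each core with boundary states $\eta,\eta'$. Given the pieces, the cores are independent bridges. Integrating over a core and its mark produces the kernel
\begin{equation}
J_{s,\lambda}(\omega,\omega')=e^{-a^2}\,\mathfrak p(\eta,\eta')\;\E\Big[e^{-\Lambda^2+s\Lambda-\lambda A(O)}\,\Big|\,\omega,\omega'\Big]\ ,
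\label{eq:J}
\end{equation}
where $A(O)$ is the area of the core. It is holomorphic for $s\in\mathbb C$ and $\Re\lambda>0$, and positive for real arguments. Because $\eta$ and $\eta'$ are regular, its modulus is at most $c\,e^{(\Re s)^2/4}$.

Placing the first gate in cell $0$ by means of \eqref{eq:transport}, we obtain for $k\ge1$
\begin{equation}
\begin{split}
\MM\big[e^{sD-\lambda A};N=k\big]=\int&\rho_-(d\omega_0)\,\rho(d\omega_1)\cdots\rho(d\omega_{k-1})\,\rho_+(d\omega_k)\\
&\times\prod_{i=0}^ke^{sD(\omega_i)-\lambda A(\omega_i)}\prod_{i=1}^kJ_{s,\lambda}(\omega_{i-1},\omega_i)\ .
\end{split}
\label{eq:chain}
\end{equation}

\subsection{The transfer operator}

Set $k_0=2K_0+2$. We say that a pair $s_1,\lambda_1>0$ is \emph{admissible} if
\begin{equation}
\MM\big[e^{s_1D-\lambda_1A};\,D>1,\ N\le k_0\big]<\infty\ .
\label{eq:adm}
\end{equation}
In that case, \emph{the weight $e^{s_1D(\omega)-\lambda_1A(\omega)}$ is integrable under $\rho$, $\rho_-$ and $\rho_+$}.

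To see this, consider under $\LL$ the event that a given strip carries a piece, and that the half-cylinder beyond each finite end has area at most $K_0$. Given the piece, the second condition has probability at least $1/4$, by regularity. On this event, $A\le A(\omega)+2K_0$ and $D>1$, and $D\ge D(\omega)$ by \eqref{eq:add}.

Since each funnel has area at least $1$, we also have $N\le k_0$. For the same reason, in a given sphere each finite end of such a strip has at most $K_0+1$ possible positions. By \eqref{eq:transport}, each of our three integrals is therefore at most $4e^{2(a+\lambda_1)K_0}(K_0+1)^2$ times \eqref{eq:adm}.

Fix an admissible pair. Let $\rho_1=e^{s_1D-\lambda_1A}\rho$, which is a finite measure, and let
\[
\Omega=\{(s,\lambda):\Re s<s_1,\ \Re\lambda>\lambda_1\}\ .
\]
For $(s,\lambda)\in\Omega$, let $T_{s,\lambda}$ be the integral operator on $L^2(\rho_1)$ with kernel
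\[
J_{s,\lambda}(\omega,\omega')\,e^{(s-s_1)D(\omega')-(\lambda-\lambda_1)A(\omega')}\ .
\]
This kernel is bounded, locally uniformly in $(s,\lambda)$. So $T$ is a holomorphic family of Hilbert--Schmidt operators. For $k\ge2$, the integral \eqref{eq:chain} equals $\langle f_-,T^{k-2}f_+\rangle$, where $\langle f,g\rangle=\int fg\,d\rho_1$. The functions $f_\pm$ come from integrating over the two end pieces. They are bounded, holomorphic in $(s,\lambda)$, and positive for real arguments.

For real $(s,\lambda)\in\Omega$, the operator $T$ is compact with a positive kernel. By Jentzsch's theorem \cite[Thm.~V.6.6]{Schaefer}, its spectral radius $\rad(s,\lambda)$ is positive and is an algebraically simple eigenvalue, with positive left and right eigenfunctions. All other eigenvalues have smaller modulus. Hence
\begin{equation}
\MM\big[e^{sD-\lambda A};N=k\big]\underset{k\to\infty}{\sim}c(s,\lambda)\,\rad(s,\lambda)^k\ ,\qquad c(s,\lambda)>0\ .
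\label{eq:PF}
\end{equation}
Thus $\Psi(s,\lambda)$ is finite if and only if $\rad(s,\lambda)<1$. Summing over $k$, we get, for complex $(s,\lambda)\in\Omega$ with $\Re s<m(\Re\lambda)^{1/d}$,
\begin{equation}
\Psi(s,\lambda)=\MM\big[e^{sD-\lambda A};D>1,\,N\le1\big]+\big\langle f_-,(1-T_{s,\lambda})^{-1}f_+\big\rangle\ .
\label{eq:renewal}
\end{equation}
The first term on the right is holomorphic in all of $\Omega$.

By \eqref{eq:small}, the pair $(s_1,1/2)$ is admissible for small $s_1$. So \eqref{eq:PF} holds at $(0,1)$. Since $D\ge N$, the integral $\Psi(s,1)$ diverges as soon as $s\ge0$ and $e^s\rad(0,1)\ge1$. We conclude that
\begin{equation}
0<m<\infty\ .
\end{equation}

\section{The mass gap}
\label{sec:gap}

In \eqref{eq:renewal}, the singularity at $s=m$ could come either from the inverse of $1-T$, or from the divergence of the weights of the pieces themselves. We now exclude the second possibility, by showing that
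\begin{equation}
\text{there is an admissible pair with }s_1>m\text{ and }\lambda_1<1\ .
\label{eq:gap}
\end{equation}
The argument is in the spirit of Kesten's pattern theorem \cite{Kesten}. A long sphere has many cells in which a gate can be created at bounded cost, so having few gates is exponentially unlikely.

\subsection{Tame cells}

Let $I_0=(1,L-1)$. Given the field outside $I_0$, let $H_0$ be the harmonic part of the field in $I_0$, and let $\bar A_0$ be the conditional expectation of the area of $I_0$. The functional
\[
\Theta_0=\max\Big\{e^{-\xi X_0}\Delta_0\,,\ e^{-\gamma X_0}\bar A_0\,,\ \sup_{[2,L-2]}|H_0-X_0|\Big\}
\]
is local and almost surely finite. Cell $j$ is \emph{tame} if $\Theta_j\le K$ and $|X_{jL}|\le K$. The number $\Nt$ of tame cells is finite, since $X$ tends to $-\infty$ at both ends.

Apply \eqref{eq:Z} with $s=m+1$, $\lambda=1/2$ and $E_0=\{\text{cell }0\text{ is not tame}\}$. Under $\PP_0$, as soon as $K\ge\Theta_0$,
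\[
Z_0=\sup_{|x|>K}\Big((m+1)\,e^{\xi x}\Delta_0-\tfrac16\,e^{\gamma x}A_0\Big)_+\ .
\]
This tends to $0$ as $K\to\infty$, because $0<\xi<\gamma$. By \eqref{eq:W0} and dominated convergence, $\E_0e^{2pZ_0}\to1$. We fix $K$ so large that \eqref{eq:crit} applies.

A tame cell has $\Delta_j\le K_1:=Ke^{\xi K}$. With $\vartheta=(m+1)K_1$, we therefore obtain
\begin{equation}
\MM\big[e^{(m+1)D-A/2-\vartheta\Nt};\,D>1\big]<\infty\ .
\label{eq:few}
\end{equation}

\subsection{Creating gates}

Suppose that cell $0$ is tame. Resample its mark, and the field in $I_0$ conditionally on the outside. We claim that, with probability at least $c_1>0$, the cell becomes a gate and the new area of $I_0$ is at most $K_2$, where $c_1$ and $K_2$ are deterministic.

The new field is $h^\circ+H_0$, where $h^\circ$ is a zero-boundary GFF. The event \eqref{eq:gate} involves it only in $(3,L-3)$. We may thus multiply $H_0$ by a fixed smooth cutoff, equal to $1$ on this strip and supported in $(\frac52,L-\frac52)$. The resulting function $f$ has finite Dirichlet norm. This holds for any outside field, tame or not, and gates have positive measure. By the Cameron--Martin theorem, $h^\circ$ itself therefore produces a gate with some probability $q_0>0$.

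For a tame cell, $|H_0|\le2K$ on $[2,L-2]$. Since $H_0$ is harmonic, $\|f\|_\nabla$ is bounded by a constant. The Cameron--Martin formula and the Cauchy--Schwarz inequality show that $h^\circ+f$ produces a gate with probability at least $q_0^2e^{-\|f\|_\nabla^2}\ge2c_1$. Finally $\bar A_0\le Ke^{\gamma K}$, and Markov's inequality gives the claim with $K_2=Ke^{\gamma K}/c_1$.

Now let $\mathcal S\ni0$ be a finite set of cells, and resample independently in all the strips $I_j$, $j\in\mathcal S$. This operation preserves $\LL$, and does not affect the gates outside $\mathcal S$.

Let $\Sigma$ be the sum of the crossing distances of the components of the complement of $\bigcup_{j\in\mathcal S}I_j$. It is unchanged by the resampling, and the new distance is at least $\Sigma$. Two applications of \eqref{eq:glue} for each $j\in\mathcal S$ show that the old distance is at most $\Sigma+\sum_{j\in\mathcal S}\Delta_j$. So, if all the cells of $\mathcal S$ were tame, $D$ decreases by at most $K_1|\mathcal S|$.

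Let $0<s<m$, and set $w=e^{sD-A}$ and $\kappa=c_1e^{-mK_1-K_2}$. We have shown that
\[
\kappa^{|\mathcal S|}\;\LL\big[w;\ \text{all cells of }\mathcal S\text{ are tame},\ N\le k_0\big]
\le\LL\big[w;\ \text{all cells of }\mathcal S\text{ are gates},\ N\le|\mathcal S|+k_0\big].
\]
We sum over $\mathcal S\ni0$. On the right, a given configuration is counted at most $(N+1)^{k_0}$ times. By \eqref{eq:transport},
\[
\kappa\;\MM\big[w\,\Nt(1+\kappa)^{\Nt-1};N\le k_0\big]\le\MM\big[w\,N(N+1)^{k_0}\big]\ .
\]
The right-hand side is finite, because $D>2N$ and $s<m$. Adding the contribution of $\Nt=0$, which is at most $\Psi(s,1)$, we obtain
\begin{equation}
\MM\big[e^{sD-A}(1+\kappa)^{\Nt};\,D>1,\ N\le k_0\big]<\infty\qquad\text{for all }0<s<m\ .
\label{eq:many}
\end{equation}

Neither $\kappa$ nor $\vartheta$ depends on $s$. Choose $t\in(0,1)$ with $t\vartheta=(1-t)\log(1+\kappa)$, and apply H\"older's inequality to \eqref{eq:few} and \eqref{eq:many}, with weights $t$ and $1-t$. The number $\Nt$ cancels out, so the pair
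\[
s_1=t(m+1)+(1-t)s\ ,\qquad\lambda_1=1-t/2
\]
is admissible. Taking $s$ close to $m$ proves \eqref{eq:gap}.

\section{Large distance asymptotics}
\label{sec:asym}
\subsection{Singularity analysis}
\label{sec:sing}

We now use the admissible pair \eqref{eq:gap}, so that $(m,1)\in\Omega$. The simple eigenvalue $\rad$ and its spectral projection $\Pi$ extend holomorphically near this point. We have $\rad(s,1)<1$ for $s<m$, and $\rad(s,1)\ge1$ for $m<s<s_1$. Hence $\rad(m,1)=1$.

The kernel of $\partial_sT$ is positive, so $\partial_s\rad(m,1)>0$ by first order perturbation theory. Near $(m,1)$, the solutions of $\rad=1$ thus form a holomorphic curve $s=m(\lambda)$. For real $\lambda$, this is the abscissa of convergence of $\Psi$. Therefore $m(\lambda)=m\lambda^{1/d}$, also for complex $\lambda$.

The operator $(1-T)^{-1}-\Pi/(1-\rad)$ is holomorphic near $(m,1)$, and $\langle f_-,\Pi f_+\rangle>0$ at that point. So \eqref{eq:renewal} gives
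\begin{equation}
\Psi(s,\lambda)=\frac{C(\lambda)}{m\lambda^{1/d}-s}+\text{a holomorphic function}\qquad\text{near }(m,1)\ ,
\label{eq:pole}
\end{equation}
where $C(\lambda)$ is holomorphic and $C:=C(1)>0$.

Let us show that there is no other singularity with the same real parts:
\begin{equation}
1-T_{m+\ii u,1+\ii v}\ \text{ is invertible for all real }(u,v)\ne(0,0)\ .
\label{eq:aper}
\end{equation}
If it is not, compactness provides $f\ne0$ with $T_{m+\ii u,1+\ii v}f=f$. Then $|f|\le T_{m,1}|f|$. Pairing with the positive left eigenfunction shows that equality holds, and thus that $|f|>0$ almost everywhere. This forces $|J_{m+\ii u,1+\ii v}|=J_{m,1}$ almost everywhere. In other words, for almost every $(\omega,\omega')$, the variable $u\Lambda-vA(O)$ lies almost surely in one coset of $2\pi\mathbb Z$.

Let $g(t)$ be smooth and supported in the core, with $0\le g\le1$ and $g=1$ on some interval. Adding $xg$ to the bridge gives an equivalent law, and leaves the two necks unchanged. So, almost surely, the continuous function
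\[
x\longmapsto u\,\Lambda(\phi+xg)-v\,A(O)(\phi+xg)
\]
takes its values in that coset for all rational $x$. It is therefore constant. But as $x\to+\infty$, the length is of exact order $e^{\xi x}$ and the area is of exact order $e^{\gamma x}$. Hence $u=v=0$, which proves \eqref{eq:aper}.

\subsection{Fixed cosmological constant}

To invert the transform \eqref{eq:Psi}, we need a bound at large $|\Im s|$. It comes from the scaling form \eqref{eq:G}.

Let $\lambda$ range over a compact subset of $\{\Re\lambda>0\}$. Choose $\theta_0>0$ so small that $\Re(\lambda e^{\ii d\theta})\ge c>0$ for $|\theta|\le2\theta_0$. By \eqref{eq:G}, $G_\lambda$ is holomorphic in the sector $|\arg r|<2\theta_0$, where $|G_\lambda(r)|\le G_c(|r|)$. By Cauchy's estimates, its first two derivatives are bounded for $|\arg r|\le\theta_0$, $|r|\ge1$. Set
\[
\widetilde\Psi(s,\lambda)=\Psi(s,\lambda)+\frac{e^s}s\,G_\lambda(1)\ .
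\]
For $0<\Re s<m(\Re\lambda)^{1/d}$, this is the two-sided transform $\int_\R dr\,e^{sr}G_\lambda(\max(r,1))$. For $\Re s<0$, two integrations by parts give
\[
\widetilde\Psi(s,\lambda)=\frac1{s^2}\Big(e^sG_\lambda'(1)+\int_1^\infty dr\,e^{sr}G_\lambda''(r)\Big)\ .
\]
When $\pm\Im s>0$, we rotate the path of integration to $1+e^{\pm\ii\theta_0}\R_+$. This continues $\widetilde\Psi$ holomorphically to $\{\Re s\le s_1,\ |\Im s|\ge M\}$ for some large $M$. It also shows that $\widetilde\Psi=O(|s|^{-2})$ there, uniformly in $\lambda$.

For $r>1$ and $\Re\lambda$ near $1$, we may thus write
\[
G_\lambda(r)=\frac1{2\ii\pi}\int_{\Re s=m/2}ds\,e^{-sr}\,\widetilde\Psi(s,\lambda)\ .
\]
We move the line of integration to $\Re s=m+\epsilon$. In the compact range $|\Im s|\le M+1$, this is justified for small $\epsilon$ by \eqref{eq:renewal}, \eqref{eq:pole} and \eqref{eq:aper}. For $\lambda$ in a small complex neighborhood of $1$, we cross exactly one pole, and find, uniformly,
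\begin{equation}
G_\lambda(r)=C(\lambda)\,e^{-m\lambda^{1/d}r}+O\big(e^{-(m+\epsilon)r}\big)\ .
\label{eq:near}
\end{equation}
For $\lambda=1+\ii v$, with $v$ in a compact subset of $\R\setminus\{0\}$, we cross no pole. So, uniformly,
\begin{equation}
G_{1+\ii v}(r)=O\big(e^{-(m+\epsilon')r}\big)\ ,
\label{eq:away}
\end{equation}
where $\epsilon'>0$ depends on the compact set. Equation~\eqref{eq:near} at $\lambda=1$, together with \eqref{eq:G}, proves \eqref{eq:main}.

\subsection{Fixed area}

The factor $e^{-m\lambda^{1/d}r}$ is the Laplace transform of a $(1/d)$-stable subordinator at time $r$. We must pass from the law of the area at fixed distance to that of the distance at fixed area. The same pair of conditionings is worked out in \cite[Secs.~3 and 4]{DG} for the total size and the root block size of block-weighted maps. In our case the stable form holds only in a large deviation regime, so we go through a local limit theorem.

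In view of \eqref{eq:G}, let $P_r$ be the law of $A=(r/R)^d$ under the probability measure
\[
\frac d{r\,G_1(r)}\,A^{-b}e^{-A}\,\nu(dR)\ .
\]
Its Fourier transform is $G_{1+\ii v}(r)/G_1(r)$. Put $y=mr/d$ and $\sigma^2=y/\delta$. For small $|v|$, Eq.~\eqref{eq:near} gives
\[
\int P_r(dA)\,e^{-\ii v(A-y)}=\Big(\frac{C(1+\ii v)}C+o(1)\Big)\,e^{-\sigma^2v^2/2+O(r|v|^3)}+O(e^{-\epsilon r})\ .
\]
By \eqref{eq:away}, this quantity is exponentially small on compact sets avoiding $v=0$. Fourier inversion and dominated convergence then show that
\[
\sigma\sqrt{2\pi}\int P_r(dA)\,g(A-y)\underset{r\to\infty}{\longrightarrow}\int_\R g
\]
for every continuous integrable $g$ whose Fourier transform has compact support.

It is classical that this implies the vague convergence of $\sigma\sqrt{2\pi}\,P_r(y+\cdot)$ to Lebesgue measure \cite[Sec.~10.2]{Breiman}. Taking for $g$ the translates of the Fej\'er kernel also bounds the mass of all unit intervals under these measures, uniformly for large $r$. Since $b>0$, it follows that
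\[
\sigma\sqrt{2\pi}\int_{A<y}P_r(dA)\,\Big(\frac Ay\Big)^be^{A-y}\longrightarrow\int_{-\infty}^0e^t\,dt=1\ .
\]

Given $x$, we choose $r$ so that $x=r\,y^{-1/d}$, which means $y=(mx/d)^\delta$. The condition $R>x$ is then the same as $A<y$, and
\[
\nu(R>x)=\frac{r\,G_1(r)}d\int_{A<y}P_r(dA)\,A^be^A\ \sim\ \frac ym\,Ce^{-dy}\;\frac{y^be^y}{\sqrt{2\pi y/\delta}}\ .
\]
This is \eqref{eq:tail}.

\subsection{Dependence on the insertions}

Let $a'>a$. A stronger drift decreases areas, so the regular states for $a$ have the required properties for $a'$ as well. We may therefore use the same gates in both models.

A middle piece together with one core has width $nL\ge L$. By \eqref{eq:girs} and \eqref{eq:J}, its weight depends on $a$ only through the factor $e^{-a^2nL/2}$. The spectral radius is the exponential growth rate of the total weight of $k$ consecutive middle pieces. Hence, wherever both sides are defined,
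\[
\rad_{a'}(s,1)\le e^{-(a'^2-a^2)L/2}\,\rad_a(s,1)\ .
\]
Suppose that $m(a')\le m(a)$. At $s=m(a')$ we would get $1=\rad_{a'}(s,1)<\rad_a(s,1)\le1$, which is absurd. Thus $m$ increases strictly with $a=Q-\alpha$, and Theorem~\ref{thm} is proved.\qed

\subsection{The example of pure gravity}

For $\alpha=\gamma=\sqrt{8/3}$ we have $d=4$ and $b=1/2$. The expansion of \eqref{eq:pure} begins with $4\lambda^{3/4}e^{-2\lambda^{1/4}r}$. This agrees with \eqref{eq:main}, with $C=4$ and $m=\epsilon=2$ in these units. Equation~\eqref{eq:tail} then gives a tail proportional to $x^{4/3}\exp(-3(x/2)^{4/3})$.

\begin{rem}
For $\alpha=\gamma$ and any $\gamma\in(0,2)$, Eq.~\eqref{eq:G} gives $\int_0^\infty r^kG_1(r)\,dr=\Gamma(k/d+\gamma_{\mathrm S})\,\E R^k$ when $k>bd$. By \eqref{eq:main}, the moments of the distance profile therefore satisfy
\[
\E R^k=\frac C{m^{k+1}}\,\frac{k!}{\Gamma(k/d+\gamma_{\mathrm S})}\,\big(1+O(e^{-ck})\big)\ .
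\]
\end{rem}

\end{document}
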